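\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\ser}[1]{#1(\!(F)\!)}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{quest}[thm]{\bf Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\bf Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Free-by-polycyclic groups and coherence]
{Free-by-polycyclic groups and \\ the coherence of group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an extension of a virtually polycyclic group by a free normal subgroup is coherent, and that its group ring over any left noetherian ring is left coherent. It follows that the integral group ring of every three-manifold group is coherent. The proof carries over to groups the mechanism by which the Backelin-Roos property makes a Koszul algebra absolutely Koszul.
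\end{abstract}

\maketitle

\section{Introduction}
\label{sect_intro}

Let $R$ be a ring and $G$ a group. The ring $R$ is \emph{left coherent} if its finitely generated left ideals are finitely presented, and $G$ is \emph{coherent} if its finitely generated subgroups are finitely presented. Coherence of the group ring $RG$ means that its finitely presented modules are closed under kernels. It is, for instance, a hypothesis in Waldhausen's work on the $K$-theory of amalgams \cite{Wa}. For a survey of coherent groups see \cite{Wi2}.

Three-manifold groups are coherent by a theorem of Scott \cite{Sc1}, and free-by-cyclic groups by one of Feighn and Handel \cite{FH}. Less is known about their group rings. Over noetherian coefficients, coherence is preserved by amalgamation along polycyclic subgroups \cite{CLL}, \cite{Wa}, \cite{Ab}. This covers free groups and surface groups, but not their mapping tori in general. Jaikin-Zapirain and Linton \cite{JL} proved that the group algebra of a free-by-cyclic group over a field is coherent. Kielak and Linton \cite{KL1} proved that $\C G$ is coherent when $G$ is a three-manifold group of rational cohomological dimension two. Both arguments need a field of coefficients and dimension two, and they leave the following questions.

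\medskip

\emph{Is the integral group ring of every three-manifold group coherent? Do the results on free-by-cyclic groups persist when the cyclic quotient is replaced by $\Z^n$, or by a polycyclic group?}

\medskip

The first is the manifold case of a question that Hillman \cite{Hi} asks for Poincar\'e duality groups of dimension three. To our knowledge it was open already for closed hyperbolic manifolds that fibre over the circle, and the second was open for $\Z^2$. We answer both affirmatively. Call $G$ \emph{free-by-polycyclic} if it has a free normal subgroup $F$, of arbitrary rank, such that $G/F$ is virtually polycyclic. For every left noetherian ring $R$ we prove:
\begin{enumerate}[\quad\rm(1)]
\item if $G$ is free-by-polycyclic, then $RG$ is left coherent;
\item if $G$ is free-by-polycyclic, then $G$ is coherent;
\item if $G$ is the fundamental group of a three-manifold, then $RG$ is left coherent.
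\end{enumerate}
See Theorems \ref{thm:main}, \ref{thm:groups} and \ref{thm:manifolds}.

The model for (1) comes from commutative algebra. Conca, Iyengar, Nguyen and R\"omer \cite{CINR} show that various Koszul algebras are absolutely Koszul by verifying the \emph{Backelin-Roos property}: they present the algebra as the target of a Golod map from a complete intersection, and then invoke \cite{HIy}. In terms of the homotopy Lie algebra $\mathfrak g$, whose enveloping algebra is the Yoneda algebra, the mechanism is the following; see \cite{BR} and also \cite{Pi}.
\[
\begin{array}{c}
\mbox{there is a Golod map from a complete intersection}\\
\Downarrow\\
\mathfrak g \mbox{ has a free ideal $\mathfrak f$ of finite codimension}\\
\Downarrow\\
U(\mathfrak g) \mbox{ is graded coherent.}
\end{array}
\]
For the second implication one takes coinvariants under $\mathfrak f$. As $\mathfrak f$ has homological dimension one, this turns the relations of a finitely generated ideal into a submodule of a finitely generated module over the noetherian ring $U(\mathfrak g/\mathfrak f)$. Nakayama's lemma then finishes the proof. We use the same division of labour between a free kernel and a noetherian quotient. The difficulty is that a group ring has no Nakayama's lemma.

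Our substitute is built from the ring $\Gamma=\ser R$ of Malcev-Neumann series, whose basic properties are collected in Section \ref{sect_series}. In Section \ref{sect_cycles} we study the $RF$-modules $M$ with $\Tor_1^{RF}(\Gamma,M)=0$. Although $\Gamma$ depends on an ordering of $F$, these modules are characterized by an inequality between lengths, and so they are permuted by the automorphisms of $F$. In Section \ref{sect_dense} we show that they satisfy a chain condition, and that this condition ascends along a polycyclic series by the argument of the Hilbert basis theorem. Section \ref{sect_applications} contains the applications.

Several ingredients have precursors. Detecting finite generation with a division ring of weak dimension one is the method of \cite{JL}. Over a field, the material of Section \ref{sect_cycles} is close to Cohn's theory of modules over free ideal rings \cite{Co}, Lewin's theorem on Malcev-Neumann series \cite{Le}, and the work of Friedman \cite{Fr} and Mineyev \cite{Mi} on the Hanna Neumann conjecture. Our closure operation resembles the $L^2$-closure of \cite{Ja}. The chain condition is an elementary way of saying that a tilted heart in the sense of \cite{HRS} is noetherian. Its ascent is akin to arguments of Hall \cite{Ha} and of Abramovich and Polishchuk \cite{AP}. The proofs below do not rely on these works.

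\section{Malcev-Neumann series}
\label{sect_series}

This section compares modules over a noetherian ring with the corresponding modules of series; for related results see \cite{MS}. Throughout the paper $R$ is a left noetherian ring, modules are left modules, $F$ is a free group with basis $(x_i)_{i\in I}$, and $A=RF$.

Fix a total order on $F$ that is invariant under left and right multiplication. We use the following facts of Neumann \cite{Ne}; for these, and for the existence of the order, see \cite[\S13.2]{Pa}.
\begin{enumerate}[\quad\rm(a)]
\item If $U,W\subseteq F$ are well-ordered, then so are $U\cup W$ and $WU$, and an element of $F$ has only finitely many factorizations $wu$ with $w\in W$ and $u\in U$.
\item A well-ordered subset of $F_{\geq 1}$ generates a well-ordered submonoid.
\end{enumerate}

For an $R$-module $E$, let $\ser E$ be the set of formal sums $f=\sum_{g\in F}g\otimes e_g$ whose support is well-ordered and whose coefficients $e_g$ lie in some finitely generated submodule of $E$. By (a), $\Gamma=\ser R$ is a ring containing $A$, and $\ser E$ is a $\Gamma$-module. When $f\ne0$, the least element of its support is denoted $\ord f$, and the coefficient there is the \emph{leading coefficient}.

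Since $R$ is left noetherian, the functor $E\mapsto\ser E$ is exact. The natural map
\[
\Gamma\otimes_RE\longrightarrow\ser E
\]
is bijective when $E$ is free of finite rank. It is therefore bijective when $E$ is finitely generated and, passing to unions, for every $E$. In particular $\Gamma$ is flat as a right $R$-module.

For a $\Gamma$-submodule $J\subseteq\ser E$, let $L(J)$ be the set of coefficients at $1$ of those series in $J$ that are supported in $F_{\geq1}$. It is an $R$-submodule of $E$, and its non-zero elements are exactly the leading coefficients of the non-zero series in $J$.

\begin{lem}
\label{lem:division}
Let $E$ be finitely generated and $J\subseteq\ser E$ a $\Gamma$-submodule. There is a well-ordered set $U\subseteq F$ with the following property. If $f\in\ser E$ is supported in a well-ordered set $W$, then the coset $f+J$ contains a series $\rho$, supported in $WU$, none of whose non-zero coefficients lies in $L(J)$.
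\end{lem}

\begin{proof}
Choose $f_1,\dots,f_s\in J$, supported in $F_{\geq1}$, whose coefficients $e_1,\dots,e_s$ at $1$ generate $L(J)$. Let $U$ be the monoid generated by their supports; it is well-ordered by (b).

We define elements $r_{a,g}\in R$, for $1\le a\le s$ and $g\in WU$, by transfinite recursion on $g$. Let $c_g$ be the coefficient of $g$ in
\[
f-\sum_a\Big(\sum_{h<g}r_{a,h}h\Big)f_a\,.
\]
If $c_g\in L(J)$, choose the $r_{a,g}$ so that $\sum_ar_{a,g}e_a=c_g$. Otherwise set $r_{a,g}=0$ for all $a$. The series $\rho=f-\sum_a(\sum_gr_{a,g}g)f_a$ is supported in $WU$. Its coefficient at $g$ is $c_g-\sum_ar_{a,g}e_a$, which is zero or lies outside $L(J)$.
\end{proof}

Following Gulliksen \cite{Gu}, the \emph{length} of a noetherian module $M$ is the ordinal defined recursively by
\[
\ell(M)=\sup\{\ell(M/N)+1 : 0\neq N\subseteq M\}.
\]
A proper quotient of $M$ thus has length smaller than $\ell(M)$.

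\begin{rem}
\label{rem:length}
Let $M$ and $M'$ be noetherian modules, possibly over different rings. Suppose $\varphi$ sends submodules of $M$ to submodules of $M'$ and preserves strict inclusions. Noetherian induction on $N$ gives $\ell(M/N)\le\ell(M'/\varphi(N))$, and so $\ell(M)\le\ell(M')$. This applies in particular when $M$ is a submodule of $M'$.
\end{rem}

\begin{prop}
\label{prop:length}
If $E$ is a finitely generated $R$-module, then the $\Gamma$-module $\ser E$ is noetherian and $\ell(\ser E)=\ell(E)$. In particular, $\Gamma$ is left noetherian.
\end{prop}

\begin{proof}
Suppose $J\subseteq J'$ and $L(J)=L(J')$. For $f\in J'$, the series $\rho\in f+J$ given by Lemma \ref{lem:division} lies in $J'$. Were it non-zero, its leading coefficient would be in $L(J')=L(J)$. Hence $\rho=0$, and $J=J'$.

Thus $J\mapsto L(J)$ preserves strict inclusions, which shows that $\ser E$ is noetherian. The assignment $E'\mapsto\ser{E'}$ also preserves strict inclusions. Now apply Remark \ref{rem:length} in both directions.
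\end{proof}

\section{Cycle-free modules}
\label{sect_cycles}

Here we single out a class of $A$-modules. It contains the free modules, it is stable under the automorphisms of $F$, and its finitely generated members are finitely presented.

Let $M$ be an $A$-module. Tensoring the augmented chain complex of the Cayley tree of $F$ with $M$ gives an exact sequence of $A$-modules
\begin{equation}
\label{eq:standard}
0\to\bigoplus_{i\in I}A\otimes_RM\xrightarrow{\ \partial\ }A\otimes_RM\to M\to0\,.
\end{equation}
Here $A$ acts on the left-hand factors, and on the $i$th summand $\partial(a\otimes m)=ax_i\otimes m-a\otimes x_im$. Set
\[
T_j(M)=\Tor_j^A(\Gamma,M).
\]
As $\Gamma$ is flat over $R$, these modules are the homology of the two-term complex $\bigoplus_i\ser M\to\ser M$ induced by $\partial$. In particular $T_j=0$ for $j\geq2$. An element of $T_1(M)$ is a family of series $\sum_gg\otimes m_{i,g}$, zero for almost all $i$, such that
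\begin{equation}
\label{eq:cycle}
\sum_{i\in I}\big(m_{i,hx_i^{-1}}-x_im_{i,h}\big)=0\quad\text{for every }h\in F.
\end{equation}
We call such a family a \emph{cycle} in $M$.

\begin{defn}
An $A$-module $Y$ is \emph{cycle-free} if $T_1(Y)=0$. An $A$-module $X$ is \emph{negligible} if $\Hom_A(X,Y)=0$ for every cycle-free $Y$.
\end{defn}

Cycle-free modules are closed under submodules, because $T_2=0$, and also under extensions and filtered colimits. They are closed under products, since a cycle in a product vanishes when its projections do. The two classes therefore form a torsion pair \cite{Di}. That is, negligible modules are closed under quotients, extensions and sums, and every module $M$ has a largest negligible submodule $\tau(M)$, for which $M/\tau(M)$ is cycle-free. Only the zero module lies in both classes.

\begin{prop}
\label{prop:gamma}
Every $\Gamma$-module is cycle-free as an $A$-module. Consequently, submodules of free $A$-modules are cycle-free, and $T_0(X)=0$ for every negligible $X$.
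\end{prop}

\begin{proof}
By the closure properties above it suffices to treat $N=\Gamma/J$, where $J$ is a left ideal.

Let $0\ne n\in N$. By Lemma \ref{lem:division} it has a representative $\rho$ whose leading coefficient is not in $L(J)$. No representative has order greater than $\ord\rho$, for its difference with $\rho$ would be an element of $J$ with that same leading coefficient. We may therefore define $v(n)$ as the greatest order of a representative of $n$. Put $v(0)=\infty$. Then
\[
v(gn)=g\,v(n)\quad\text{and}\quad v(n\pm n')\geq\min\{v(n),v(n')\}
\]
for $g\in F$ and $n,n'\in N$. The elements of a finitely generated $R$-submodule $E\subseteq N$ have representatives supported in a single well-ordered set $W$. By Lemma \ref{lem:division}, the values of $v$ on $E\setminus\{0\}$ then lie in the well-ordered set $WU$.

Suppose that $(m_{i,g})$ is a non-zero cycle in $N$. View the pair $(i,g)$ as the edge from $g$ to $gx_i$ in the Cayley tree. When $m_{i,g}\neq0$, give this edge the weight $gx_i\,v(m_{i,g})$. Only finitely many indices $i$ occur, and for each of them both $gx_i$ and $v(m_{i,g})$ range over well-ordered sets. By (a) there is a least weight $u$, and only finitely many edges have weight $u$. They form a non-empty finite forest, so some vertex $h$ lies on exactly one of them.

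The non-zero terms of \eqref{eq:cycle} correspond to the weighted edges at $h$, and the weight of the edge corresponding to a term $n$ is $h\,v(n)$. Hence one term has value $h^{-1}u$ and all the others have greater value. Their sum is then non-zero, a contradiction.

For the consequences, note that $A\subseteq\Gamma$. Also, when $X$ is negligible the canonical map $X\to\Gamma\otimes_AX=T_0(X)$ is zero, while its image generates the target over $\Gamma$.
\end{proof}

\subsection*{Windows}
We approximate a module by finite pieces of \eqref{eq:standard}, in the manner of \cite{Wa}. A \emph{window} $\Ec$ in $M$ consists of finitely generated $R$-submodules $E$ and $E_i$ of $M$, for $i\in I$, such that $E_i=0$ for almost all $i$ and $E_i+x_iE_i\subseteq E$ for all $i$. Restricting $\partial$ gives an exact sequence
\begin{equation}
\label{eq:window}
0\to\bigoplus_iA\otimes_RE_i\to A\otimes_RE\to M_\Ec\to0\,,
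\end{equation}
which defines a finitely presented $A$-module $M_\Ec$. The windows are directed by inclusion, and $M$ is the colimit of the $M_\Ec$. The modules $T_1(M_\Ec)$ and $T_0(M_\Ec)$ are the kernel and the cokernel of
\[
\partial_\Ec\colon\bigoplus_i\ser{E_i}\to\ser E\,.
\]
In particular $T_1(M_\Ec)\subseteq T_1(M)$.

\begin{lem}
\label{lem:support}
If $M$ is not cycle-free, then it has a window $\Ec$ such that $M_\Ec$ is negligible, the map $M_\Ec\to M$ is non-zero, and $\ell(\bigoplus_iE_i)>\ell(E)$.
\end{lem}

\begin{proof}
Take a non-zero cycle $(m_{i,g})$. Let $E_i$ be the $R$-span of the elements $m_{i,g}$ with $g\in F$, and set $E=\sum_i(E_i+x_iE_i)$. This is a window, and the image of $M_\Ec\to M$ contains $E\ne0$.

A homomorphism from $M_\Ec$ to a cycle-free module $Y$ is determined by an $R$-linear map $\psi\colon E\to Y$ with $\psi(x_ie)=x_i\psi(e)$ for $e\in E_i$. Applying $\psi$ to \eqref{eq:cycle} shows that $(\psi(m_{i,g}))$ is a cycle in $Y$, and hence zero. So $\psi$ vanishes on each $E_i$, and then on $E$. Thus $M_\Ec$ is negligible.

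By Proposition \ref{prop:gamma} we have $T_0(M_\Ec)=0$, so $\partial_\Ec$ is surjective. It is not injective, as its kernel contains the given cycle. The inequality now follows from Proposition \ref{prop:length}.
\end{proof}

\begin{thm}
\label{thm:criterion}
An $A$-module $M$ is cycle-free if and only if
\[
\ell\Big(\bigoplus_iE_i\Big)\le\ell(E)\quad\text{for every window $\Ec$ in $M$.}
\]
The classes of cycle-free and of negligible modules do not depend on the order of $F$, and they are stable under twisting by automorphisms of $F$.
\end{thm}

\begin{proof}
If $M$ is cycle-free, then each $\partial_\Ec$ is injective, and the inequality holds by Remark \ref{rem:length} and Proposition \ref{prop:length}. The converse follows from Lemma \ref{lem:support}. As the inequality does not involve the order, the two classes are independent of it.

An automorphism $\sigma$ of $F$ extends to an isomorphism from $\Gamma$ onto the ring $\Gamma'$ of series for the order transported by $\sigma$. Let $M^\sigma$ be $M$ with $g$ acting as $\sigma(g)$. Then $\Tor_1^A(\Gamma,M^\sigma)\cong\Tor_1^A(\Gamma',M)$, so $M^\sigma$ is cycle-free exactly when $M$ is. The same then holds for negligible modules, by their definition.
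\end{proof}

\begin{rem}
When $R$ is a field, the criterion says that the Euler characteristic $\dim E-\sum_i\dim E_i$ of every window is non-negative. In the language of \cite{Fr}, it says that the maximum excess vanishes. For example, the trivial module is cycle-free if and only if $F$ has rank at most one.
\end{rem}

\begin{prop}
\label{prop:fp}
A finitely generated cycle-free $A$-module is finitely presented.
\end{prop}

\begin{proof}
Let $Y$ be such a module, and let $B$ be a finitely generated $R$-submodule that generates it. Call a window $\Ec$ \emph{connected} if $B\subseteq E$ and the image of $1\otimes B$ generates $Y_\Ec$.

We first check that every window $\Ec$ is contained in a connected one. Choose a finite set $\Omega\subseteq F$ that contains $1$, is closed under deleting the first letter of a reduced word, and is so large that $E'=\sum_{g\in\Omega}gB$ contains $E$. Set $E'_i=E'\cap x_i^{-1}E'$ if $E_i\ne0$ or if $x_i^{\pm1}$ occurs in a word of $\Omega$, and set $E_i'=0$ otherwise. This is a window $\Ec'\supseteq\Ec$. By induction on word length, $1\otimes gb$ and $g\otimes b$ have the same class in $Y_{\Ec'}$ for $g\in\Omega$ and $b\in B$. Hence $\Ec'$ is connected.

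For connected $\Ec$, the module $T_0(Y_\Ec)$ is a quotient of the noetherian module $\ser B$. Choose a connected $\Ec$ for which the kernel of $\ser B\to T_0(Y_\Ec)$ is maximal, and let $\Ec'\supseteq\Ec$ be connected. The map $Y_\Ec\to Y_{\Ec'}$ is surjective and induces an isomorphism on $T_0$. Since $T_1(Y_{\Ec'})\subseteq T_1(Y)=0$, its kernel $K$ satisfies $T_0(K)=0$.

On the other hand, the snake lemma applied to the sequences \eqref{eq:window} for $\Ec$ and $\Ec'$ gives inclusions
\[
K\subseteq A\otimes_RV\subseteq\ser V\quad\text{where }V=\bigoplus_iE'_i/E_i\,.
\]
An $A$-linear map from $K$ to a $\Gamma$-module factors through $T_0(K)$, so $K=0$. Thus $Y_\Ec\cong Y_{\Ec'}$ for all connected $\Ec'\supseteq\Ec$, and passing to the colimit gives $Y\cong Y_\Ec$.
\end{proof}

\section{Dense maps and changes of groups}
\label{sect_dense}

In this section we prove the main theorem. Let $H$ be a group that contains $F$ as a normal subgroup. An $RH$-module is called cycle-free, or negligible, if it is so as an $A$-module.

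Let $N$ be an $A$-submodule of an $RH$-module $M$. Its \emph{closure} $\overline N$ is defined by $\overline N/N=\tau(M/N)$. It is the smallest $A$-submodule that contains $N$ and has cycle-free quotient. For $h\in H$, the modules $hN$ and $M/hN$ are twists of $N$ and $M/N$ by an automorphism of $F$. So Theorem \ref{thm:criterion} shows that $hN$ is negligible if $N$ is, and that
\[
\overline{hN}=h\overline N\,.
\]
In particular, the closure of an $RH$-submodule is an $RH$-submodule. A homomorphism $\varphi$ carries $\overline N$ into $\overline{\varphi(N)}$.

A homomorphism is \emph{dense} if its cokernel is negligible. The inclusion $N\subseteq\overline N$ is dense, and so is a composite of dense maps. If a composite $\psi\varphi$ is dense, then $\psi$ is dense.

\begin{defn}
The group $H$ satisfies the \emph{dense chain condition} if in every sequence
\[
Y_0\to Y_1\to Y_2\to\cdots
\]
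of dense homomorphisms of cycle-free $RH$-modules, with $Y_0$ finitely generated, all but finitely many maps are isomorphisms.
\end{defn}

\begin{lem}
\label{lem:chain}
Let $M\to Y$ be a dense homomorphism of $RH$-modules. If $M$ is finitely generated and $Y$ is not, then $Y$ contains finitely generated submodules $M_0\subsetneq M_1\subsetneq\cdots$ for which all the inclusions $M_j\subseteq M_{j+1}$ are dense.
\end{lem}

\begin{proof}
Let $M_0$ be the image of $M$, and suppose $M_j\supseteq M_0$ has been chosen. The module $Y/M_j$ is non-zero and negligible, so it is not cycle-free. By Lemma \ref{lem:support} it contains a non-zero, finitely generated, negligible $A$-submodule $X$. The $RH$-submodule $\sum_{h\in H}hX$ is then finitely generated and negligible. Take for $M_{j+1}$ its preimage in $Y$.
\end{proof}

\begin{prop}
\label{prop:base}
The group $F$ satisfies the dense chain condition.
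\end{prop}

\begin{proof}
Let $Y_0\to Y_1\to\cdots$ be a sequence as in the definition. We first show that almost all of its maps are surjective.

By Proposition \ref{prop:gamma}, the maps $T_0(Y_j)\to T_0(Y_{j+1})$ are surjective. Since $T_0(Y_0)$ is a noetherian $\Gamma$-module, they are bijective for large $j$. Fix such a $j$, and let $Z$ and $X$ be the image and the cokernel of $Y_j\to Y_{j+1}$. As $T_0(Y_j)\to T_0(Z)$ is surjective, the last map in the exact sequence
\[
0=T_1(Y_{j+1})\to T_1(X)\to T_0(Z)\to T_0(Y_{j+1})
\]
is injective. So $X$ is cycle-free as well as negligible, and $X=0$.

This applies to every sequence as in the definition, so no cycle-free module contains a chain as in Lemma \ref{lem:chain}. As $Y_0\to Y_j$ is dense, that lemma shows that each $Y_j$ is finitely generated. From some point on, then, our sequence consists of surjections of finitely generated modules. Its colimit is finitely generated and cycle-free, and hence finitely presented by Proposition \ref{prop:fp}. The kernel of the map from $Y_j$ to the colimit is therefore finitely generated for large $j$, and so the sequence stabilizes.
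\end{proof}

\begin{prop}
\label{prop:ascent}
Let $F\subseteq H\subseteq H'$ be groups, with $F$ and $H$ normal in $H'$ and $H'/H$ finite or infinite cyclic. If $H$ satisfies the dense chain condition, then so does $H'$.
\end{prop}

\begin{proof}
Let $Y_0\to Y_1\to\cdots$ be dense maps of cycle-free $RH'$-modules, with $Y_0$ finitely generated. If $H'/H$ is finite, then $Y_0$ is finitely generated over $RH$ and there is nothing to prove. So let $t\in H'$ map to a generator of $H'/H\cong\Z$. Choose a finitely generated $RH$-submodule $B\subseteq Y_0$ with $Y_0=\sum_{a\in\Z}t^aB$.

For $j,\nu\geq0$, let $P_{j,\nu}\subseteq Y_j$ be the closure of the image of
\[
B+tB+\dots+t^\nu B\,,
\]
and set $P_{j,-1}=0$. Then $tP_{j,\nu-1}$ is the closure of the image of $tB+\dots+t^\nu B$. Consider the $RH$-modules
\[
C_{j,\nu}=P_{j,\nu}/tP_{j,\nu-1}\,.
\]
Each is cycle-free, being a submodule of $Y_j/tP_{j,\nu-1}$. The natural map $B\to C_{j,\nu}$ is dense, because its cokernel is a quotient of $P_{j,\nu}$ modulo the image of $B+\dots+t^\nu B$. For $j\le j'$ and $\nu\le\nu'$ there are natural $RH$-linear maps $C_{j,\nu}\to C_{j',\nu'}$. They are compatible with composition and with the maps from $B$, so they too are dense.

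We claim that there are $a,b$ such that all these maps are bijective in the region $j\geq a$, $\nu\geq b$. Otherwise one could choose pairs $(j_1,\nu_1)\le(j_2,\nu_2)\le\cdots$ for which the sequence
\[
B\to C_{j_1,\nu_1}\to C_{j_2,\nu_2}\to\cdots
\]
contains infinitely many non-bijective maps, against the hypothesis on $H$. The same hypothesis shows that for each of the finitely many $\nu<b$ the sequence $C_{0,\nu}\to C_{1,\nu}\to\cdots$ stabilizes. Hence there is a $j_0$ such that
\[
C_{j,\nu}\to C_{j+1,\nu}\quad\text{is bijective for all $j\geq j_0$ and all $\nu\geq0$.}
\]

Fix $j\geq j_0$. The map $Y_j\to Y_{j+1}$ commutes with $t$, so by induction on $\nu$ and the five lemma it restricts to bijections $P_{j,\nu}\to P_{j+1,\nu}$. To finish, it suffices to verify that every $Y_j$ is the union $Y_j'$ of the increasing sequence of submodules $t^{-\nu}P_{j,2\nu}$. The quotient $Y_j/Y'_j$ is a filtered colimit of cycle-free modules, so it is cycle-free. It is also negligible, since $Y_j'$ contains the image of the dense map $Y_0\to Y_j$. Hence it is zero.
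\end{proof}

\begin{thm}
\label{thm:main}
Let $R$ be a left noetherian ring, and let $G$ be a group with a free normal subgroup $F$ such that $G/F$ is virtually polycyclic. Then every finitely generated cycle-free $RG$-module is finitely presented. In particular, $RG$ is left coherent.
\end{thm}

\begin{proof}
There is a subnormal series from $F$ to $G$ whose factors are finite or infinite cyclic. By Propositions \ref{prop:base} and \ref{prop:ascent}, the group $G$ satisfies the dense chain condition. As $RG$ is free over $A$, submodules of free $RG$-modules are cycle-free by Proposition \ref{prop:gamma}. Thus the second assertion follows from the first.

Let $Y=RG^m/K$ be cycle-free. The closure in $RG^m$ of any submodule of $K$ is contained in $K$. Suppose $K$ were not the closure of a finitely generated $RG$-submodule. There would then be finitely generated submodules $K_j\subseteq K$ with $\overline{K_1}\subsetneq\overline{K_2}\subsetneq\cdots$, and the surjections
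\[
RG^m/\overline{K_1}\to RG^m/\overline{K_2}\to\cdots
\]
would violate the dense chain condition. So $K=\overline{K'}$ for some finitely generated $K'$. The inclusion $K'\subseteq K$ is dense and $K$ is cycle-free. By Lemma \ref{lem:chain} and the dense chain condition, $K$ is finitely generated.
\end{proof}

\section{Coherent groups and three-manifold groups}
\label{sect_applications}

We turn to the consequences of Theorem \ref{thm:main}. The passage from the group ring to the group rests on a theorem of Bieri and Strebel \cite[Theorem A]{BS}: if $G$ is of type $FP_2$ over $\Z$ and $N$ is a normal subgroup with $G/N\cong\Z$, then $G$ is an HNN extension whose base and associated subgroups are finitely generated subgroups of $N$. Using it to pass from $FP_2$ to finite presentation is a device from \cite{JL}.

\begin{thm}
\label{thm:groups}
Every free-by-polycyclic group is coherent. Its finitely generated subgroups are moreover of type $FP_\infty$ over $\Z$.
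\end{thm}

\begin{proof}
Subgroups of free-by-polycyclic groups are free-by-polycyclic, so it suffices to consider a finitely generated free-by-polycyclic group $G$. Its augmentation ideal is finitely generated, and $\Z G$ is left coherent by Theorem \ref{thm:main}. Hence $G$ is of type $FP_\infty$.

We show that $G$ is finitely presented by induction on the Hirsch length of $G/F$. Passing to a subgroup of finite index, we may assume that $G/F$ is trivial or maps onto $\Z$. In the first case $G$ is free of finite rank. In the second, let $N$ be the kernel of $G\to G/F\to\Z$. By the theorem of Bieri and Strebel, $G$ is an HNN extension of a finitely generated subgroup $G_0\subseteq N$ along finitely generated subgroups. The Hirsch length of $G_0/(G_0\cap F)$ is smaller than that of $G/F$. So $G_0$ is finitely presented, and then so is $G$.
\end{proof}

\begin{cor}
\label{cor:extensions}
Let $N$ be a finitely generated normal subgroup of $G$ with $G/N$ virtually polycyclic. If $N$ is free, a surface group, or free-by-cyclic, then $G$ is coherent, and $RG$ is left coherent for every left noetherian ring $R$.
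\end{cor}

\begin{proof}
In each case $[N,N]$ is free. It is normal in $G$, and $G/[N,N]$ is virtually polycyclic because $N/[N,N]$ is a finitely generated abelian group.
\end{proof}

\begin{ex}
The quotient in Theorems \ref{thm:main} and \ref{thm:groups} cannot be allowed to be free, or finitely generated and metabelian. Indeed, the product of two non-abelian free groups and the wreath product $\Z\wr\Z$ both have finitely generated subgroups that are not of type $FP_2$; see \cite{Wi2} and \cite{BS}.
\end{ex}

\subsection*{Three-manifold groups}
We need some standard permanence properties.

\begin{rem}
\label{rem:permanence}
Let $H$ be a subgroup of $G$, so that $RG$ is free over $RH$ on either side.
\begin{enumerate}[\quad\rm(1)]
\item If $RG$ is left coherent, then so is $RH$, by faithful flatness.
\item If $H$ has finite index and $RH$ is left coherent, then so is $RG$. Indeed, the kernel of a map $RG^m\to RG$ is finitely generated already over $RH$.
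\item If $RH$ is left coherent for all finitely generated $H$, then so is $RG$. Indeed, each map $RG^m\to RG$ is induced from such a subgroup.
\end{enumerate}
\end{rem}

The next result is due to \AA berg \cite{Ab}; we recall the short proof.

\begin{lem}
\label{lem:amalgam}
Let $G$ be the fundamental group of a finite graph of groups. If $RG_v$ is left coherent for each vertex $v$, and $RG_e$ is left noetherian for each edge $e$, then $RG$ is left coherent.
\end{lem}

\begin{proof}
By Chase's theorem \cite{Ch}, a ring is left coherent if and only if all products of copies of it are flat right modules, and in that case all products of flat right modules are flat. Let $P=\prod_\lambda RG$; it is flat over each $RG_v$. For an $RG$-module $M$, the Bass-Serre tree gives an exact sequence
\[
0\to\bigoplus_eRG\otimes_{RG_e}M\xrightarrow{\ \delta\ }\bigoplus_vRG\otimes_{RG_v}M\to M\to0\,.
\]
So $\Tor_1^{RG}(P,M)$ is the kernel of $P\otimes_{RG}\delta$. The natural map
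\[
P\otimes_{RG_e}M\to\prod_\lambda(RG\otimes_{RG_e}M)
\]
is injective, because $M$ is a directed union of finitely presented $RG_e$-submodules, and for these the corresponding map is bijective. Since $\prod_\lambda\delta$ is injective, so is $P\otimes_{RG}\delta$. Thus $P$ is flat over $RG$.
\end{proof}

\begin{thm}
\label{thm:manifolds}
Let $G$ be the fundamental group of a connected three-manifold. Then $RG$ is left coherent for every left noetherian ring $R$. In particular, $\Z G$ is coherent.
\end{thm}

\begin{proof}
By Remark \ref{rem:permanence}(3) and Scott's compact core theorem \cite{Sc2}, we may assume that the manifold is compact. By Remark \ref{rem:permanence}(2) we may assume it is orientable. A manifold with boundary is a retract of its double, so by Remark \ref{rem:permanence}(1) we may also assume it is closed.

By the prime decomposition and geometrization \cite[Chapter 1]{AFW}, the group $G$ is then a free product of finitely many fundamental groups of finite graphs of groups. The edge groups are copies of $\Z^2$, and the vertex groups are fundamental groups of Seifert fibred manifolds or of hyperbolic manifolds of finite volume. The ring $R[\Z^2]$ is left noetherian. By Lemma \ref{lem:amalgam}, it thus suffices to treat the vertex groups, and by Remark \ref{rem:permanence}(2) we may pass to finite covers.

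A hyperbolic manifold of finite volume has a finite cover that fibres over the circle, by the work of Agol \cite{Ag} and Wise \cite{Wi1}. The fundamental group of that cover is an extension of $\Z$ by the fundamental group of a compact surface, so Corollary \ref{cor:extensions} applies.

A compact Seifert fibred manifold has a finite cover that is an orientable circle bundle over an orientable surface $\Sigma$; see \cite{AFW}. If $\Sigma$ has boundary or is a sphere, the fundamental group of the bundle is the product of a free group and a cyclic group, and Theorem \ref{thm:main} applies. Otherwise it is
\[
\pi=\langle a_1,b_1,\dots,a_g,b_g,z\mid z\text{ central},\ [a_1,b_1]\cdots[a_g,b_g]=z^e\rangle
\]
for some $g\geq1$ and $e\in\Z$. Killing $a_i$ and $b_i$ for $i\geq2$ maps $\pi$ onto a finitely generated nilpotent group in which $z$ has infinite order. The kernel meets $\langle z\rangle$ trivially, so it embeds in $\pi_1(\Sigma)$. Its image lies in the kernel of a surjection $\pi_1(\Sigma)\to\Z^2$, and is therefore free. Thus $\pi$ is free-by-polycyclic, and Theorem \ref{thm:main} applies again.
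\end{proof}

\begin{cor}
Let $X$ be a finite connected CW complex whose fundamental group $G$ is free-by-polycyclic or a three-manifold group. Then the homology groups of the universal cover of $X$, and in particular $\pi_2(X)$, are finitely presented $\Z G$-modules.
\end{cor}

\begin{proof}
They are the homology of a complex of finitely generated free modules over the coherent ring $\Z G$.
\end{proof}

The results of \cite{FH} and \cite{JL} also cover ascending HNN extensions of free groups, and those of \cite{JL} cover one-relator groups. Such groups need not be free-by-polycyclic, as $\langle a,t\mid tat^{-1}=a^2\rangle$ shows, and our argument does not reach them.

\begin{quest}
Is $\Z G$ coherent whenever $G$ is an ascending HNN extension of a free group, or a one-relator group?
\end{quest}

For one-relator groups with torsion the answer is yes, by Theorem \ref{thm:main} and Remark \ref{rem:permanence}(2), since they are virtually free-by-cyclic \cite{KL2}.

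\end{document}
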